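# Singular integrals and uniform rectifiability in the first Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Intrinsic Lipschitz graphs are the basic 3-rectifiable sets of the first Heisenberg group, but the Riesz transform can be unbounded on them. We determine which odd singular integrals should take its place. A smooth odd kernel, homogeneous of degree $-3$, is $L^2$-bounded on every intrinsic Lipschitz graph if and only if two of its moments vanish on the horizontal lines meeting the vertical axis. We also prove the David–Semmes theorem for this geometry. A 3-regular set is uniformly rectifiable, in the sense of iterated big pieces of intrinsic Lipschitz graphs, if and only if all odd kernels with these two vanishing moments are bounded on it.

## 1. Introduction

Lipschitz graphs owe their place in harmonic analysis to two theorems. Every smooth odd Calderón–Zygmund kernel of the right dimension defines an $L^2$-bounded operator on them. Conversely, David and Semmes [DS1, DS2] showed that an Ahlfors regular set on which all these operators are bounded is *uniformly rectifiable*: it is assembled from Lipschitz graphs in a scale-invariant way.

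Chousionis, Fässler and Orponen [CFO1] began the search for such a theory for 3-dimensional sets in the first Heisenberg group $\mathbb H$. They proposed the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano as building blocks, proved a weak geometric lemma for them, and named singular integrals as the long-term goal. The geometric side has since grown considerably [NY1, NY2, FOR]. On the analytic side, boundedness was obtained on graphs with additional regularity [CFO2, FO1], and Orponen [O] asked which 3-dimensional singular integrals in $\mathbb H$ are the natural ones.

The two sides then separated. Chousionis, Li and Young [CLY1] found intrinsic Lipschitz graphs on which the Heisenberg Riesz transform is unbounded. They also showed that the vertical $\beta$-numbers of intrinsic Lipschitz graphs satisfy a Carleson estimate with exponent 4, and in general with no smaller exponent [CLY1, CLY2]. Recently, Hoffman and Jaye [HJ] deduced the estimate with exponent 2 from the boundedness of all horizontally odd kernels, and Cao [C] proved it equivalent to the boundedness of the Riesz transform. These results describe a class of sets that omits some intrinsic Lipschitz graphs. They leave open whether the graphs have a singular integral theory of their own. We show that they do.

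Write points of $\mathbb H$ as $p=(z,t)$, $z=x+iy$; further notation is in Section 2. A *kernel* is a smooth function $K\colon\mathbb H\setminus\{0\}\to\mathbb C$ with
$$|\partial_x^a\partial_y^b\partial_t^cK(p)|\le C_{a,b,c}\|p\|^{-3-a-b-2c},\qquad a,b,c\ge0.\tag{1.1}$$
It is *odd* if $K(-z,-t)=-K(z,t)$, and *homogeneous* if $K(rz,r^2t)=r^{-3}K(z,t)$ for $r>0$. It is *bounded on $E$* if the operators
$$T_\varepsilon f(p)=\int_{E\setminus B(p,\varepsilon)}K(p^{-1}\cdot q)f(q)\,d\mathcal H^3(q)$$
are bounded on $L^2(\mathcal H^3|_E)$, uniformly in $\varepsilon>0$.

**Definition 1.1.** A kernel is *balanced* if it is odd and, for all $z\ne0$ and $t\neq0$,
$$\int_{\mathbb R}K(\rho z,t)\,\rho\,d\rho=0\qquad\text{and}\qquad \mathrm{p.v.}\!\int_{\mathbb R}K(\rho z,t)\,\frac{d\rho}{\rho}=0 .$$

Every kernel that is even in $z$ and odd in $t$ is balanced, for instance $t(|z|^4+t^2)^{-5/4}$. Another example is
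$$\bar z\,\frac{32|z|^4t^2-3(|z|^4+t^2)^2}{(|z|^4+t^2)^3}=-\bar z\,(\rho\partial_\rho+1)(\rho\partial_\rho+3)\frac1{\rho^4+t^2},\qquad\rho=|z|.$$
Its integral in $t$ is the Cauchy kernel $\pi/z$. Here is our first main result.

**Theorem 1.2.**

1. *A balanced kernel is bounded on every intrinsic $L$-Lipschitz graph in $\mathbb H$. The bound depends only on $L$ and the constants in (1.1).*
2. *A homogeneous kernel whose odd part is not balanced is unbounded on some smooth intrinsic Lipschitz graph.*

*In particular, a homogeneous odd kernel is bounded on all intrinsic Lipschitz graphs if and only if it is balanced.*

We know of no earlier example of a nonzero homogeneous kernel that is bounded on all these graphs. The odd part of the Riesz kernel is $z|z|^2(|z|^4+16t^2)^{-3/2}$, which is not balanced. Thus part 2 contains the counterexample of [CLY1].

Call a regular set *uniformly rectifiable* if it has big pieces of sets with big pieces of intrinsic Lipschitz graphs. In Euclidean space this is one of the equivalent definitions [AS]. Our second main result says that the balanced kernels detect exactly this class.

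**Theorem 1.3.** *For a regular set $E\subset\mathbb H$, the following are equivalent.*

- (a) *Every balanced kernel is bounded on $E$.*
- (b) *$E$ satisfies the bilateral weak geometric lemma for vertical planes.*
- (c) *$E$ is uniformly rectifiable.*

As in [DS1], condition (a) includes non-homogeneous kernels. We do not know whether a single balanced kernel suffices.

Several ideas below are borrowed. The route from singular integrals to flatness through symmetric measures follows [DS1, MP]; see also [O, HJ]. Section 3.3 is modelled on Euclidean arguments in [DS2, AS, HMM]. Estimating $T1$ by Carleson sequences and quasiorthogonality is in the spirit of Tolsa [T]. The surfaces in Section 5 use the long bumps of Naor and Young [NY2]. These were combined with a stopping time and a first variation of $T1$ in [CLY1].

Section 2 collects background. Section 3 proves (a)$\Rightarrow$(b)$\Rightarrow$(c). Section 4, which has its own introduction, proves part 1 of Theorem 1.2 and (c)$\Rightarrow$(a). Section 5 proves part 2.

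## 2. Preliminaries

We take $\mathbb H=\mathbb C\times\mathbb R$ with
$$(z,t)\cdot(z',t')=(z+z',\,t+t'+\tfrac12\operatorname{Im}\bar zz'),\qquad \delta_r(z,t)=(rz,r^2t).$$
Set $\|(z,t)\|=\max\{|z|,|t|^{1/2}\}$ and $d(p,q)=\|p^{-1}\cdot q\|$. Balls are closed. Left translations and dilations are affine maps of $\mathbb R^3$, so balls are convex.

A nonzero measure $\mu$ is *regular* if $\mu(B(p,r))\sim r^3$ for all $p\in\operatorname{spt}\mu$ and all $r>0$. A closed set $E$ is *regular* if $\mathcal H^3|_E$ is regular with support $E$. Thus regular sets are unbounded, as in [DS1]. They are also porous. Given uniformly regular measures whose supports contain $0$, a subsequence converges weakly to a regular measure, and the distance functions to the supports converge locally uniformly.

A regular set $E$ has *big pieces* of a family $\mathcal F$ if each ball $B(p,r)$, $p\in E$, admits $F\in\mathcal F$ with $\mathcal H^3(E\cap F\cap B(p,r))\gtrsim r^3$. All constants of the members of $\mathcal F$ are required to be uniform.

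Call $f(z,t)=n\cdot z+c$ *normalised* if $n\in\mathbb R^2$ is a unit vector. Then $|f|$ is the distance to the vertical plane $\{f=0\}$. With $d_E=\operatorname{dist}(\cdot,E)$, put
$$b\beta(p,r)=r^{-1}\min_{f\text{ normalised}}\ \sup_{B(p,r)}\big|d_E-|f|\big|.$$
The *bilateral weak geometric lemma* (BWGL) states that, for all $\varepsilon>0$, $p_0\in E$ and $m\in\mathbb Z$,
$$\sum_{k\ge m}\mathcal H^3\{p\in E\cap B(p_0,2^{-m}):b\beta(p,2^{-k})>\varepsilon\}\lesssim_\varepsilon2^{-3m}.\tag{2.1}$$

For $w=(y,t)\in\mathbb R^2$, write $\|w\|=\max\{|y|,|t|^{1/2}\}$ and $U_A=\{\|w\|\le A\}$. The *intrinsic graph* of $f\colon\mathbb R^2\to\mathbb R$ is the image of $\Phi_f(w)=(0,y,t)\cdot(f(w),0,0)$. We have
$$D_f(w,w'):=\Phi_f(w)^{-1}\cdot\Phi_f(w')=\Big(f(w')-f(w),\ y'-y,\ t'-t-\tfrac{f(w)+f(w')}2(y'-y)\Big).$$
A function $\phi$ is *intrinsic $L$-Lipschitz* if
$$|\phi(w')-\phi(w)|\le L\,\|(y'-y,\ t'-t-\phi(w)(y'-y))\|.\tag{2.2}$$
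Intrinsic Lipschitz graphs are the graphs of such functions and their rotations about the $t$-axis. They are regular, and $\mathcal H^3$ on the graph is comparable to the image of Lebesgue measure. The distribution
$$\nabla^\phi\phi=\partial_y\phi+\partial_t(\phi^2/2)$$
is a function bounded by $L$. See [FS], [CMPS, Proposition 4.7] and [CFO1, Section 4.2].

We use four known theorems.

**Theorem A** [CLY2, Theorem 1.3]. *Let $\Gamma$ be an intrinsic $L$-Lipschitz graph. Put $\beta_\Gamma(q,r)=\inf_Vr^{-4}\int_{\Gamma\cap B(q,r)}\operatorname{dist}(\cdot,V)\,d\mathcal H^3$, the infimum being over vertical planes. Then*
$$\int_{\Gamma\cap B(p,R)}\int_0^R\beta_\Gamma(q,r)^4\,\frac{dr}r\,d\mathcal H^3(q)\lesssim_LR^3,\qquad p\in\Gamma,\ R>0.$$

**Theorem B** [FOR]. *Let $\Sigma$ be closed and unbounded, with $\mathcal H^3(\Sigma\cap B(p,r))\lesssim r^3$. Suppose that every ball $B(p,r)$, $p\in\Sigma$, contains two balls of radius $\gtrsim r$ lying in different components of $\mathbb H\setminus\Sigma$. Then $\Sigma$ is regular and has big pieces of intrinsic Lipschitz graphs, with constants depending only on those in the hypotheses.*

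**Theorem C** (David's big piece theorem [FO2, Theorem 6.3], together with Cotlar's inequality). *Suppose that an odd kernel is uniformly bounded on a family of uniformly regular sets. Then it is bounded, with a quantitative bound, on each regular set having big pieces of that family.*

**Theorem D** [DJS]. *Let $\mu$ be regular.*

1. *If $K$ is an odd kernel with compact support in $\mathbb H\setminus\{0\}$, its operator $T$ on $L^2(\mu)$ satisfies $\|T\|\lesssim1+\|T1\|_{BMO(\mu)}$. The constant depends only on regularity and (1.1).*
2. *Let $\mathsf E_k$, $k\in\mathbb Z$, be integral operators with $\mathsf E_k1=1$. Suppose that their kernels are symmetric, $C2^{4k}$-Lipschitz, and supported where $d\le C2^{-k}$. Then $\|f\|_2^2\lesssim\sum_k\|(\mathsf E_k-\mathsf E_{k-1})f\|_2^2$ for $f\in L^2(\mu)$.*

Fix real functions $h_\pm\in C_c^\infty(\frac12,1)$ with $\int h_\pm\rho^{\pm1}d\rho=1$ and $\int h_\pm\rho^{\mp1}d\rho=0$.

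**Lemma 2.1.** *An odd kernel can be written as $K=\sum_{j\in\mathbb Z}K_j$, where the $K_j$ are odd, satisfy (1.1) uniformly, and are supported in $\{2^{-j-2}\le\|p\|\le2^{-j}\}$. If $K$ is balanced, the $K_j$ can be taken balanced. The kernel $K$ is bounded on a regular set if and only if the sums $\sum_{m\le j<n}K_j$ are uniformly bounded on it.*

*Proof.* Let $\eta$ be smooth and even, with $\eta=0$ on $B(0,\frac12)$ and $\eta=1$ off $B(0,1)$. In general we set $K^{(0)}=\eta K$. If $K$ is balanced, let
$$m_\pm(\theta,t)=\mathrm{p.v.}\!\int_{\mathbb R}(\eta K)(\rho e^{i\theta},t)\rho^{\pm1}d\rho.$$
These functions have bounded derivatives of all orders and vanish for $|t|\ge1$. They are even in $t$ and change sign under $\theta\mapsto\theta+\pi$. Hence
$$K^{(0)}(\rho e^{i\theta},t):=(\eta K)(\rho e^{i\theta},t)-\tfrac12\sum_\pm m_\pm(\theta,t)h_\pm(\rho),\qquad\rho\ge0,$$
is balanced, vanishes on $B(0,\frac12)$, and equals $K$ off $B(0,1)$.

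Define $K^{(j)}$ in the same way at scale $2^{-j}$, and put $K_j=K^{(j+1)}-K^{(j)}$. The partial sums differ from sharp double truncations by operators dominated by the maximal function. ∎

**Lemma 2.2.** *Let $\mu$ be regular. For each $k$, let $v$ range over a $c2^{-k}$-separated subset of $\operatorname{spt}\mu$. Let $e_{v,k}$ be a $C2^k$-Lipschitz function with $\mu$-mean zero, supported in $B(v,C2^{-k})$. Then*
$$\sum_{v,k}2^{3k}|\langle f,e_{v,k}\rangle|^2\lesssim\|f\|_2^2 .\tag{2.3}$$
*Moreover, $b_j(p):=\int K_j(p^{-1}\cdot q)\,d\mu(q)$ satisfies $|b_j|\lesssim1$, $\operatorname{Lip}b_j\lesssim2^j$, and*
$$\Big|\int b_j\,e_{v,k}\,d\mu\Big|\lesssim2^{-3k}2^{-|j-k|}.\tag{2.4}$$
*For $j\ge k$, (2.4) does not require mean zero.*

*Proof.* For $i\ge k$ we have $|\langle e_{v,k},e_{v',i}\rangle|\lesssim2^{k-i}2^{-3i}$, and the product vanishes unless $d(v,v')\lesssim2^{-k}$. Apply Schur's test, with weights $2^{-3k/2}$, to the Gram matrix of the functions $2^{3k/2}e_{v,k}$. This gives (2.3).

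The bounds on $b_j$ follow from (1.1) and oddness, and they give (2.4) for $j<k$. For $j\ge k$, use
$$\int b_je\,d\mu=\tfrac12\iint K_j(p^{-1}\cdot q)(e(p)-e(q))\,d\mu(p)\,d\mu(q).\qquad∎$$

## 3. A sufficient condition for uniform rectifiability

### 3.1. The geometric part

**Proposition 3.1.** *Let $\mu$ be a regular measure with support $E$. Suppose that $\int\psi(p^{-1}\cdot q)\,d\mu(q)=0$ for all $p\in E$ and all balanced $\psi\in C_c^\infty(\mathbb H\setminus\{0\})$. Then $E$ is a vertical plane.*

*Proof.* Call $p\in E$ *symmetric* if $\mu$ is invariant under $q\mapsto p\cdot q^{-1}\cdot p=2p-q$. Euclidean lines have dimension at most 2 in $\mathbb H$, so they are $\mu$-null.

*Step 1: a non-symmetric point produces rays.* Suppose that $p$ is not symmetric, and translate it to $0$. Let $\nu\ne0$ be $\mu$ minus its image under $q\mapsto-q$. Off the $t$-axis, use cylindrical coordinates $(\rho,\theta,t)$.

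If a test function $\psi$ there satisfies $\int_0^\infty\psi\,\rho^{\pm1}d\rho\equiv0$, then $\psi(q)-\psi(-q)$ is balanced, so $\int\psi\,d\nu=0$. For an arbitrary test function, apply this to $\psi-\sum_\pm h_\pm(\rho)\int\psi\,\rho^{\pm1}d\rho$. We get
$$\nu=\rho^{-1}d\rho\otimes\nu_1+\rho\,d\rho\otimes\nu_2$$
for signed Radon measures $\nu_1,\nu_2$ in $(\theta,t)$. Local finiteness near the axis forces $\nu_1=0$.

Since $\nu$ is odd and nonzero, its positive part $\sigma=\rho\,d\rho\otimes\nu_2^+$ is nonzero. Also $\sigma\le\mu$. For fixed $\theta$ and $C$, the set $\{\rho\le R,\ |t|\le C\}$ is covered by $O(R)$ unit balls, while its $\sigma$-measure is a multiple of $R^2$. This multiple must vanish.

Undoing the translation, we have a nonzero measure $\sigma_p\le\mu$ that vanishes on all vertical planes through $p$. It is carried by
$$A_p=\{q:\ z_q\ne z_p\ \text{ and }\ q\cdot(s(z_q-z_p),0)\in E\text{ for all }s>-1\}.$$

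*Step 2: all points are symmetric.* Let $p,p'$ be non-symmetric with $z_p\ne z_{p'}$, and let $V$ be the vertical plane through both. We claim that $A=(A_p\cap A_{p'})\setminus V$ is null.

Otherwise, take a density point $q\in A$. Let $E_\infty$ be a subsequential limit of $\delta_{1/r}(q^{-1}\cdot E)$ as $r\to0$. By density and lower regularity, each point of $E_\infty$ is a limit of points of $\delta_{1/r}(q^{-1}\cdot A)$. So $E_\infty$ is invariant under right multiplication by the horizontal subgroups with directions $z_q-z_p$ and $z_q-z_{p'}$. These directions are independent, so the subgroups generate $\mathbb H$. Thus $E_\infty=\mathbb H$, which is not regular. This proves the claim.

It follows that $\sigma_p\perp\sigma_{p'}$. The non-symmetric points form a relatively open subset of $E$. If it is nonempty, it has positive measure, so it meets uncountably many vertical lines. But $\mu$ cannot dominate uncountably many mutually singular nonzero measures.

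*Step 3: conclusion.* Assume $0\in E$, and let $G$ be the closed group of Euclidean translations preserving $\mu$. Then $2E\subset G\subset E$. So $E$ contains the identity component $V$ of $G$, and is a locally finite union of translates of $V$.

Since lines are null and $E\ne\mathbb H$, the subspace $V$ is a plane. Near $V$, the measure $\mu$ is a positive multiple of Euclidean area on $V$. If $V$ is not vertical, then $V=p\cdot\{t=0\}$ for some $p\in V$. Then $\mu(B(p,r))\sim r^2$ for small $r$, which is impossible. So $V$ is vertical. If $G\neq V$, then $\mu(B(0,R))\gtrsim R^4$ for large $R$. Hence $E=G=V$. ∎

### 3.2. The abstract part

*Proof of (a)$\Rightarrow$(b).* Let $\mu=\mathcal H^3|_E$, and let $\psi\in C_c^\infty(\mathbb H\setminus\{0\})$ be balanced. Write $\psi_k=2^{3k}\psi\circ\delta_{2^k}$ and $\psi_k\mu(p)=\int\psi_k(p^{-1}\cdot q)\,d\mu(q)$.

For $(a_k)\in\ell^\infty$, the kernel $\sum a_k\psi_k$ is balanced. Apply the uniform boundedness principle to its truncations, restricted to balls. This gives a common bound for all $\|(a_k)\|_\infty\le1$. Averaging over signs and testing on indicators of balls, we obtain
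$$\sum_{k\ge m}\int_{B(p_0,2^{-m})}|\psi_k\mu|^2\,d\mu\lesssim_\psi2^{-3m}.\tag{3.1}$$

Choose a sequence $\psi^1,\psi^2,\dots$ of such functions that is uniformly dense among those supported in $\{1/n\le\|p\|\le n\}$, for every $n$. Put
$$\Sigma_n(p,k)=2^{3k}\sum_{i\le n}\int_{B(p,n2^{-k})}|\psi^i_k\mu|^2\,d\mu .$$
For each $\varepsilon>0$, there is $n$ such that $b\beta(p,2^{-k})>\varepsilon$ implies $\Sigma_n(p,k)>1/n$. Otherwise, rescale counterexamples to $p=0$, $k=0$, and pass to a weak limit. The limit satisfies the hypothesis of Proposition 3.1, yet its support has $b\beta(0,1)\ge\varepsilon$.

Now (2.1) follows from (3.1), Fubini's theorem and Chebyshev's inequality. ∎

### 3.3. BWGL implies uniform rectifiability

We will close the holes of $E$ with spheres and apply Theorem B. Two elementary facts are needed.

**(F1)** *If $B$ is a ball of radius $\rho$, then $\mathcal H^3(\partial B\cap B(q,r))\lesssim\min\{r,\rho\}^3$. If $q\in\partial B$ and $r\le\rho$, both $B(q,r)\cap B$ and $B(q,r)\setminus B$ contain balls of radius $\gtrsim r$.*

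Normalise the smaller ball to $B(0,1)$. The boundary of a convex set in $B(0,1)$ is covered by $O(s^{-2})$ Euclidean $s$-balls, hence by $O(s^{-3})$ Heisenberg $s$-balls. This gives the first bound. Convexity gives the exterior ball, and reduces the interior one to the volume bound $|B\cap B(q,r)|\gtrsim r^4$. By symmetry, take $B=B(0,1)$ and $q=(a,0,t)$ with $a,t\ge0$. Then $q\cdot(x,y,\tau)\in B$ whenever $-r/2\le x\le-r/4$, $-r/4\le y\le0$ and $-r^2/4\le\tau\le0$.

**(F2)** *Let $\eta$ be small. Suppose that $f,f'$ are normalised and $\big||f|-|f'|\big|\le3\eta\rho$ on $B(q,\rho)$. Then, for one choice of sign, $|\nabla f\mp\nabla f'|\lesssim\eta$, and $|f\mp f'|\lesssim\eta\rho$ on $B(q,4\rho)$.*

Indeed, $B(q,\rho)$ contains a ball of radius $\rho/4$ on which neither function changes sign.

*Proof of (b)$\Rightarrow$(c).* Fix a small absolute constant $\eta$, and put $c=10^{-5}$ and $\varepsilon=\eta c/1000$. By scaling, it suffices to treat a unit ball $B_0$ centred on $E$. By (2.1), there are $N\lesssim1$ and a compact set $F\subset E\cap B_0$ with $\mathcal H^3(F)\gtrsim1$ such that each $p\in F$ has $b\beta(p,2^{-k})>\varepsilon$ for at most $N$ integers $k\ge0$.

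*Step 1: the surface.* For $k\ge0$, let $\mathcal N_k$ be a maximal $c2^{-k}$-separated subset of $F$. For $x\in\mathcal N_k$, call $(x,k)$ *bad* if $k=0$ or $b\beta(x,2^{-k})>2\varepsilon$. Select the balls $B(x,3c2^{-k})$ with $(x,k)$ bad. If $(x,k)$ is bad and $k\ge1$, then
$$b\beta(p,2^{1-k})>\varepsilon\qquad\text{for }p\in E\cap B(x,2^{-k}).\tag{3.2}$$

For $y\in E\setminus F$, put $r_y=d_F(y)/10$. Take a maximal disjoint family of balls $B(y,r_y/10)$, and select also the corresponding *Whitney balls* $B(y,r_y)$. The balls $B(y,r_y/4)$ cover $E\setminus F$. Considering a point of $E$ nearest to $q$, we get
$$d_F(q)\le15\,d_E(q)\qquad\text{if $q$ lies in no Whitney ball.}\tag{3.3}$$
Let $\Sigma$ be the union of $F$ and the boundaries of all selected balls.

*Step 2: upper regularity.* Only $O(1)$ selected balls of radius at least $r$ meet a given ball $B(q,r)$. For Whitney balls, this holds because their radii are comparable to $d_F(q)$. For the others, the centre of the smallest one lies in all the corresponding balls $B(x,2^{-k})$. So by (3.2), at most $N+1$ values of $k$ occur.

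The cubes of the radii of the smaller selected balls meeting $B(q,r)$ sum to $O(r^3)$. This follows from disjointness for Whitney balls, and from (3.2) and (2.1) for the others. With (F1), we conclude that $\Sigma$ is closed and $\mathcal H^3(\Sigma\cap B(q,r))\lesssim r^3$. It is unbounded because $E$ is.

Also, $\Sigma$ is porous. In any ball of radius $r$, first choose a ball of radius $\gtrsim r$ at distance $\gtrsim r$ from $E$. Then use (F1) to avoid the $O(1)$ spheres that meet it.

*Step 3: two balls.* Let $x\in\Sigma$ and $r>0$, and let $\tau$ be a small constant. If a selected sphere of radius at least $\tau r$ meets $B(x,r/2)$, then (F1) and porosity give the two balls required in Theorem B. Assume that there is no such sphere. Then $d_F(x)\le11\tau r$.

We must have $r<100c$. Indeed, if $r$ exceeds a large constant $r_1$, regularity gives a point of $E\cap B(x,r/4)$ at distance $\gtrsim r$ from $F$. A Whitney ball containing it provides an excluded sphere. If $100c\le r\le r_1$, a ball with $k=0$ provides one.

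Choose $k\ge1$ with $r/16<2^{-k}\le r/8$, and $x_0\in\mathcal N_k$ within $r/8$ of $x$. By our assumption, $(x_0,k)$ is not bad. Put $s=c2^{-k}$. Some normalised $f$ satisfies
$$\big|d_E-|f|\big|\le\eta s/500\quad\text{on }B(x_0,10^5s).\tag{3.4}$$
By porosity, there are points $a,b$ within $s/10$ of $x_0\cdot(\pm s\nabla f,0)$ and at distance $\gtrsim r$ from $\Sigma$. Then $f(a)\ge0.8s$, $f(b)\le-0.8s$, and $d_E(a),d_E(b)\in[0.7s,1.1s]$. No Whitney ball contains $a$, again by our assumption.

It remains to show that no path $\gamma\subset\mathbb H\setminus\Sigma$ joins $a$ to $b$. Suppose that one does, and let $D=\operatorname{diam}\gamma\ge1.6s$. The path avoids $F$ and all Whitney balls, so it avoids $E$. It stays in a selected ball with $k=0$, so $D\le6c$.

*Step 4: flatness along the path.* We claim that, for $q\in\gamma$ and $d_E(q)\le\rho\le4D$, some normalised $f_{q,\rho}$ satisfies
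$$\big|d_E-|f_{q,\rho}|\big|\le\eta\rho\quad\text{on }B(q,20\rho).\tag{3.5}$$

If $\rho<D/180$, choose $i$ with $15\rho\le c2^{-i}<30\rho$. Then $i\ge1$. By (3.3), $q\in B(x',2c2^{-i})$ for some $x'\in\mathcal N_i$. The ball $B(x',3c2^{-i})$ has diameter less than $D$, so $\gamma$ meets its boundary. Thus $(x',i)$ is not bad, and (3.5) holds even on $B(q,7\rho/c)$.

If $\rho\ge D/180$, it suffices to approximate $d_E$ within $\eta D/180$ on $B(a,81D)$. When $D\le400s$, use (3.4). When $D>400s$, apply the previous case to $(a,D/200)$.

*Step 5: the path stays on one side.* Use only radii $\rho\in\{2^is:i\in\mathbb Z\}$. Let $\rho_0$ be the one in $[2D,4D)$, so that $d_E<\rho_0$ on $\gamma$. Consider the pairs $(q,\rho)$ with $q\in\gamma$ and $d_E(q)\le\rho\le\rho_0$.

Fact (F2) applies to $f_{q,\rho}$ and $f_{q',\rho'}$ if $\rho\le\rho'\le2\rho$ and $d(q,q')\le2\rho$. Say that the two functions *agree* if their difference, rather than their sum, is small. Choose their signs so that $f_{q,\rho_0}$ agrees with $f_{a,\rho_0}$, and $f_{q,\rho}$ agrees with $f_{q,2\rho}$. By descending induction on $\rho$, the functions $f_{q,\rho}$ and $f_{q',\rho}$ agree whenever $d(q,q')\le2\rho$. Indeed, they are joined by a chain of at most three agreements, so their gradients differ by $O(\eta)$.

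For $\rho\le8d_E(q)$, we have $|f_{q,\rho}(q)|\ge\rho/9$. So the sign of $f_{q,\rho}(q)$ is independent of such $\rho$, and it is locally constant on $\gamma$. However, $f_{a,2s}$ and $f_{b,2s}$ are both close to the same one of $\pm f$. The signs at $a$ and $b$ therefore differ, a contradiction.

Theorem B now applies to $\Sigma\supset F$ with uniform constants. This proves (c). ∎

## 4. Singular integrals on intrinsic Lipschitz graphs

### 4.1. Introduction, continued

Suppose that a graph deviates from a vertical plane by a function $u$ of size $\beta$. One dyadic piece of $T1$ is then a linear expression in $u$, plus $O(\beta^2)$. For a balanced kernel, the linear expression involves only $\partial_yu$. The Burgers equation turns $\partial_yu$ into the intrinsic gradient plus another quadratic term. The intrinsic gradient is bounded, so its oscillations are square summable. The quadratic terms are square summable by Theorem A.

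Since the exponent 4 is sharp, we cannot lose even a logarithm when adding the scales. We therefore change the plane of linearisation one scale at a time, and show that each change has a quadratic cost.

Fix an intrinsic $L$-Lipschitz function $\phi$ and a balanced kernel $K=\sum K_j$. We work on $\mathbb R^2$ with Lebesgue measure and the metric $d(w,w')=\|D_\phi(w,w')\|$. Constants may depend on $L$ and on (1.1).

### 4.2. Cells and Carleson estimates

A *cell* of generation $k$ is a pair $Q=(v,k)$, where $v$ ranges over a fixed maximal $2^{-k}$-separated set. Denote their family by $\mathcal D_k$. With $r=2^{-k}$, put $|Q|=r^3$ and
$$P_Q(y,t)=v+(ry,\ r\phi(v)y+r^2t).\tag{4.1}$$
Passing to *the coordinates of $Q$* means replacing each graphing function $f$ by $r^{-1}(f\circ P_Q-\phi(v))$. This left translates and dilates its graph. It replaces $\nabla^\phi\phi$ by $(\nabla^\phi\phi)\circ P_Q$, and $K_j$ by a kernel with the properties of $K_{j-k}$. In these coordinates, $|\phi(w)|\le L\|w\|$ and $d(0,w)\sim\|w\|$.

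A cell $R\in\mathcal D_i$, $i\ge k$, is *near $Q$* if its centre lies within $C2^{-k}$ of $v$. The linear part of $P_Q^{-1}P_R$ then has norm $\lesssim2^{k-i}$.

A *bump at $Q$* is a function $h$ such that $h\circ P_Q$ is supported in $U_C$ and has $C^3$ norm at most $C$. Bumps are $O(2^k)$-Lipschitz for $d$. The usual normalisation gives a partition of unity $\{\chi_Q\}_{Q\in\mathcal D_k}$ by nonnegative bumps with $\int\chi_Q\sim|Q|$.

Call $\ell(y,t)=a+sy$ *affine*, and write $|\ell|=|a|+|s|$. The map $S_\ell(y,t)=(y,t+ay+sy^2/2)$ preserves area. Let $u=(f-\ell)\circ S_\ell$, $\xi=(y,t)$, $x=u(w)$ and $x'=u(w+\xi)$. Direct computation gives
$$D_f(S_\ell w,S_\ell(w+\xi))=\big(sy+x'-x,\ y,\ t-(x+x')y/2\big),\tag{4.2}$$
$$(\nabla^ff)\circ S_\ell=s+\partial_yu+\partial_t(u^2/2).\tag{4.3}$$

In the coordinates of $Q$, let $\ell_Q$ be the orthogonal projection of $\phi$ onto the affine functions in $L^2(U_1)$. Then $|\ell_Q|\lesssim1$. In the same coordinates, define
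$$\beta_Q=\|\phi-\ell_Q\|_{L^2(U_A)},\qquad\alpha_Q=\sup_\zeta\Big|\int\zeta\,\nabla^\phi\phi\Big|,\qquad\omega_Q=\alpha_Q+\beta_Q^2 .$$
The supremum is over $\zeta$ supported in $U_A$ with $\|\zeta\|_{C^1}\le1$ and $\int\zeta=0$. The constant $A$ is so large that $U_A$ contains the bounded regions of integration in Sections 4.3 and 4.4. Those regions do not depend on $A$.

If $R$ is near $Q$ and of the same or the next generation, then, in the coordinates of $Q$,
$$|\ell_R-\ell_Q|\lesssim\|\phi-\ell_Q\|_{L^1(U_A)}\lesssim\beta_Q.\tag{4.4}$$
Indeed, $\ell_R-\ell_Q$ is the projection of $\phi-\ell_Q$ on the unit box of $R$.

**Lemma 4.1.** *For every cell $Q_0$, we have $\sum_{Q\text{ near }Q_0}\omega_Q^2|Q|\lesssim|Q_0|$.*

*Proof.* The bound for $\alpha_Q^2$ is (2.3), applied to $\nabla^\phi\phi$ restricted to a ball.

For $\beta_Q^4$, first consider $\beta'_Q=\|\phi-\ell_Q\|_{L^1(U_{A'})}$, where $A'\gg A$. Given a vertical plane $\{n_1x+n_2y=c\}$ with $|n|=1$, put $\lambda=\|n_1\phi+n_2y-c\|_{L^1(U_{A'})}$. If $|n_1|$ is smaller than a suitable constant, then $\lambda\gtrsim1\gtrsim\beta_Q'$. Otherwise, $\phi$ is within $O(\lambda)$ of an affine function in $L^1(U_{A'})$, and again $\beta_Q'\lesssim\lambda$. Thus $\beta_Q'\lesssim\beta_\Gamma(\Phi_\phi(w),r)$ for $Q=(v,k)$, $d(w,v)\le2^{-k}$ and $r\in[C'2^{-k},2C'2^{-k}]$. Theorem A gives the required bound for $(\beta_Q')^4$.

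The functions $\phi_i=\sum_{R\in\mathcal D_i}\chi_R\ell_R$ converge uniformly to $\phi$. As in (4.4),
$$|\phi_{i+1}-\phi_i|\lesssim2^{-i}\sum_{R\in\mathcal D_i}\chi_R\beta_R',\qquad\text{and}\qquad|\phi_k-\ell_Q|\lesssim2^{-k}\beta_Q'\ \text{ on }P_Q(U_A).$$
Taking $L^4$ norms and using Hölder's inequality, we get
$$\beta_Q^4|Q|\lesssim\sum_{i\ge k}2^{k-i}\sum_{R}(\beta'_R)^4|R|,$$
where $R\in\mathcal D_i$ has its centre within $C'2^{-k}$ of $v$. Sum over $Q$. ∎

**Lemma 4.2.** *In the coordinates of $Q$, let $u=(\phi-\ell_Q)\circ S_{\ell_Q}$. If $\zeta$ is supported in $U_C$ and $\int\zeta=0$, then $|\int u\,\partial_y\zeta|\lesssim\|\zeta\|_{C^1}\,\omega_Q$.*

*Proof.* By (4.3) and $\int\zeta=0$,
$$\int u\,\partial_y\zeta=-\int(\zeta\circ S_{\ell_Q}^{-1})\nabla^\phi\phi-\tfrac12\int u^2\partial_t\zeta.\qquad∎$$

### 4.3. Linearisation

The first order Taylor polynomial in $(x,x')$ of $K_j$, evaluated at (4.2), is
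$$K_j(sy,y,t)+x'\kappa^+_s(\xi)-x\kappa_s^-(\xi),\qquad\kappa_s^\pm(y,t)=\big(\partial_xK_j\mp\tfrac y2\partial_tK_j\big)(sy,y,t).\tag{4.5}$$
For every $s$,
$$\int K_j(sy,y,t)\,d\xi=0,\qquad\int y\,\kappa_s^\pm\,d\xi=0,\qquad\int\kappa^\pm_s(y,t)\,dy\equiv0.\tag{4.6}$$
The first two identities follow from oddness and integration in $t$. The third uses that $K_j$ is balanced, since
$$\int\kappa_s^\pm\,dy=\partial_s\,\mathrm{p.v.}\!\int K_j(sy,y,t)\frac{dy}y\ \mp\ \tfrac12\partial_t\int K_j(sy,y,t)\,y\,dy .$$
Consequently, for bounded $s$,
$$\kappa_s^+=\partial_yM,\qquad\operatorname{spt}M\subset U_{2^{-j}},\qquad\|M\|_{L^1}\lesssim1,\qquad\int M=0.\tag{4.7}$$

For a function $H(w,w')$ and an affine $\ell$, define
$$\Lambda(f,H)=\iint K_j(D_f(w,w'))H(w,w')\,dw\,dw',$$
$$\Lambda_\ell(H)=\Lambda(\ell,H)+\frac d{d\sigma}\Big|_{\sigma=0}\Lambda(\ell+\sigma(\phi-\ell),H).$$
Thus $\Lambda_\ell(H)$ is the linear approximation to $\Lambda(\phi,H)$ based at $\ell$.

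**Lemma 4.3.** *Let $j\ge0$ and $|\ell_0|,|\ell_1|\lesssim1$. Suppose that $H(w,w')$ vanishes when $w=w'$ or $w\notin U_C$, and has $C^3$ norm $\lesssim1$ on $U_A\times U_A$. Then*
$$|\Lambda_{\ell_1}(H)-\Lambda_{\ell_0}(H)|\lesssim2^{-j}|\ell_1-\ell_0|\big(|\ell_1-\ell_0|+\|\phi-\ell_0\|_{L^1(U_A)}\big).$$

*Proof.* Write $S=S_\ell$. By (4.5), the derivative of $\Lambda(\cdot,H)$ at $\ell$ is integration against a function $G_\ell$. It is supported in $U_A$ and given by
$$G_\ell(Sw)=\int\big[\kappa_s^+(\xi)H(S(w-\xi),Sw)-\kappa_s^-(\xi)H(Sw,S(w+\xi))\big]\,d\xi .$$
The two factors containing $H$, and their first derivatives in $(a,s,w)$, are $C^2$ in $\xi$ and vanish at $\xi=0$. On $U_{2^{-j}}$, each therefore equals a constant times $y$, plus $O(4^{-j})$. The functions $\kappa_s^\pm$ and $\partial_s\kappa_s^\pm$ have $L^1$ norm $O(2^j)$, and they annihilate $y$ by (4.6). Hence
$$\|G_\ell-G_{\ell'}\|_\infty\lesssim2^{-j}|\ell-\ell'|$$
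for bounded $\ell,\ell'$. With $\ell_\sigma=\ell_0+\sigma(\ell_1-\ell_0)$, the lemma follows from
$$\Lambda_{\ell_1}(H)-\Lambda_{\ell_0}(H)=\int_0^1\!\!\int(\ell_1-\ell_0)(G_{\ell_\sigma}-G_{\ell_1})\,dw\,d\sigma+\int(\phi-\ell_0)(G_{\ell_1}-G_{\ell_0})\,dw.\qquad∎$$

### 4.4. The main estimate

Write $b_j(w)=\int K_j(D_\phi(w,w'))\,dw'$ and $\omega_i=\sum_{R=(v',i)\in\mathcal D_i}\omega_R\mathbf 1_{B(v',2^{1-i})}$.

**Proposition 4.4.** *Let $h$ be a bump at $Q=(v,k)$ with $\int h=0$. Then, for every $j$,*
$$\Big|\int b_jh\Big|\lesssim2^{-|j-k|/2}\sum_{i=\min\{j,k\}}^{\max\{j,k\}}\int_{B(v,C2^{-k})}\omega_i .$$

*Proof for $j\ge k$.* Use the coordinates of $Q$, so that $k=0$. Put $H_0(w,w')=\frac12(h(w)-h(w'))$. By oddness, $\Lambda(f,H_0)=\iint K_j(D_f(w,w'))h(w)\,dw\,dw'$ for every $f$. In particular, $\int b_jh=\Lambda(\phi,H_0)$. Define
$$\Lambda^0=\Lambda_{\ell_Q}(H_0),\qquad\Lambda^i=\sum_{R\in\mathcal D_i}\Lambda_{\ell_R}(\chi_RH_0)\quad(1\le i\le j),$$
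where $\chi_R$ is evaluated at $w$. In generation 0 we thus use the single cell $Q$, with $\chi_Q$ replaced by 1. Only cells near $Q$ contribute to these sums.

Let $u$ be as in Lemma 4.2. By (4.5)–(4.7),
$$\Lambda^0=\int u\,\partial_y\zeta,\qquad\zeta=(h\circ S_{\ell_Q})*M.$$
Also $\int\zeta=0$ and $\|\zeta\|_{C^1}\lesssim2^{-j}$, by (4.7). Hence $|\Lambda^0|\lesssim2^{-j}\omega_Q$.

Next, by linearity in $H$,
$$\Lambda^{i+1}-\Lambda^{i}=\sum_{R\in\mathcal D_{i},\,R'\in\mathcal D_{i+1}}(\Lambda_{\ell_{R'}}-\Lambda_{\ell_R})(\chi_R\chi_{R'}H_0),\qquad0\le i<j.$$
Each $R$ interacts with $O(1)$ cells $R'$. In the coordinates of $R$, the function $\chi_R\chi_{R'}H_0$ has $C^3$ norm $O(2^{-i})$ on bounded sets, and the kernel has index $j-i$. The change of coordinates contributes a factor $|R|$. So Lemma 4.3 and (4.4) give
$$|\Lambda^{i+1}-\Lambda^i|\lesssim2^{-i}2^{i-j}\sum_{R\in\mathcal D_i\text{ near }Q}\beta_R^2|R| .$$

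Finally, let $R\in\mathcal D_j$ and use its coordinates. The kernel now has bounded second derivatives. Let $f$ be on the segment from $\ell_R$ to $\phi$. If one of $w,w'$ is bounded and $\|D_f(w,w')\|\le1$, then the other is bounded too. Taylor's formula along this segment gives
$$|\Lambda(\phi,H_0)-\Lambda^j|\lesssim2^{-j}\sum_{R\in\mathcal D_j\text{ near }Q}\beta_R^2|R| .$$
Adding the three estimates proves this case.

*Proof for $j<k$.* For $j\le i\le k$, choose $Q^i\in\mathcal D_i$ with centre within $2^{-i}$ of $v$, and with $Q^k=Q$. Use the coordinates of $R=Q^j$, so that $j=0$. Put $S=S_{\ell_R}$ and $u=(\phi-\ell_R)\circ S$.

Let $\Psi(\xi,x,x')$ be the remainder in the expansion (4.5). For bounded $x$, it vanishes outside a bounded set of $\xi$. For bounded $x$ and $x'$,
$$|\nabla_\xi\Psi|\lesssim x^2+x'^2,\qquad|\partial_x\Psi|\lesssim|x|+|x'|.$$
By (4.6) and (4.7),
$$b_0(Sw)=\int u(w')\,\partial_yM(w'-w)\,dw'+\int\Psi(w'-w,u(w),u(w'))\,dw'.$$
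By Lemma 4.2, the first term has gradient $O(\omega_R)$ for bounded $w$. Hence, for $w,w_1\in\Omega:=S^{-1}(\operatorname{spt}h)$,
$$|b_0(Sw)-b_0(Sw_1)|\lesssim|w-w_1|\big(\omega_R+u(w)^2\big)+|u(w)-u(w_1)|\big(|u(w)|+|u(w_1)|+\beta_R\big).$$

We may enlarge $\Omega$ to $S^{-1}(P_Q(U_C))$. It then has area $\sim|Q|$ and Euclidean diameter $O(2^{-k})$. Put $\sigma=\sum_{i=0}^k\beta_{Q^i}$, and split $\phi-\ell_R=(\phi-\ell_Q)+(\ell_Q-\ell_R)$. On $P_Q(U_C)$, the first term has quadratic mean $O(2^{-k}\beta_Q)$. By (4.4), the second has size and slope $O(\sigma)$ there. So $u$ has quadratic mean $O(\sigma)$ on $\Omega$, and $u(w)-u(w_1)$ has quadratic mean $O(2^{-k}\sigma)$ on $\Omega\times\Omega$. Since $\int h=0$,
$$\Big|\int b_0h\Big|\lesssim2^{-k}(\omega_R+\sigma^2)|Q|\lesssim(k+1)2^{-k}|Q|\sum_{i=0}^k\omega_{Q^i}.$$
This implies the claim. ∎

### 4.5. Proof of part 1 of Theorem 1.2

By Lemma 2.1 and Theorem D, it suffices to bound finite sums $\sum_{j\in J}b_j$ uniformly in $BMO$. Fix a ball $B$ of radius $2^{-m}$. The terms with $j<m$ have total oscillation $O(1)$ on $B$. Let $F$ be the sum of the other terms. Let $\eta$ be a $2^m$-Lipschitz cutoff, equal to 1 on $B$ and supported in $2B$. We show that $\|\eta F\|_2^2\lesssim2^{-3m}$.

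Part 2 of Theorem D applies to
$$\mathsf E_kf=\sum_{Q\in\mathcal D_k}\chi_Q\frac{\int f\chi_Q}{\int\chi_Q}.$$
Put $\Delta_k=\mathsf E_k-\mathsf E_{k-1}$. Then $\Delta_kf(w)=2^{3k}\int fh_w$, where $h_w$ is a bump with mean zero at a cell of generation $k$ centred within $2^{-k}$ of $w$.

For $k\le m$, apply (2.4) to $\eta h_w$ at scale $2^{-m}$. We get $|\Delta_k(\eta F)|\lesssim2^{3(k-m)}$, with support of measure $O(2^{-3k})$. These $k$ contribute $O(2^{-3m})$ to $\sum_k\|\Delta_k(\eta F)\|_2^2$.

For $k>m$, the function $\Delta_k(\eta F)$ is supported in $CB$. Write $\eta h_w=\eta(w)h_w+(\eta-\eta(w))h_w$. Apply Proposition 4.4 to the first term. For the second, use (2.4) if $j\ge k$, and $|b_j|\lesssim1$ if $j<k$. We obtain
$$|\Delta_k(\eta F)(w)|\lesssim\sum_{i\ge m}2^{-|i-k|/2}\,2^{3k}\!\int_{B(w,C2^{-k})}\omega_i\ +\ (k-m+1)2^{m-k}.$$
Averaging over balls of a fixed radius is bounded on $L^2$. So Young's inequality and Lemma 4.1 give
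$$\sum_{k>m}\|\Delta_k(\eta F)\|_2^2\lesssim\sum_{i\ge m}\int_{C'B}\omega_i^2+2^{-3m}\lesssim2^{-3m}.\qquad∎$$

### 4.6. Uniform rectifiability implies boundedness

Combine part 1 of Theorem 1.2 with two applications of Theorem C. This gives (c)$\Rightarrow$(a), and completes the proof of Theorem 1.3. ∎

## 5. Necessity of the moment conditions

We prove part 2 of Theorem 1.2. If $K$ is bounded on a set, so is $K(p^{-1})$, by duality. We may therefore assume that $K$ is odd, homogeneous and not balanced.

Decompose $K$ as in Lemma 2.1, with $K_j=2^{3j}K_0\circ\delta_{2^j}$. For an intrinsic Lipschitz function $f$ and $e\in C_c^1(\mathbb R^2)$ with mean zero, put
$$\tau(f,e)=\sum_j\iint K_j(D_f(w,w'))\,e(w)\,dw\,dw'.$$
By (2.4), the series converges geometrically. Hence $\tau$ is continuous when $f$ converges locally uniformly with bounded intrinsic Lipschitz constant, and $e$ converges in $C^1$ with bounded support.

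**Lemma 5.1.** *A smooth function $f$ with $|\nabla^ff|\le1$ is intrinsic 4-Lipschitz.*

*Proof.* Solutions of $t'(y)=f(y,t(y))$ satisfy $|t''|\le1$. They are global and do not cross. If two of them have gap $\Delta>0$ and difference of slopes $m$ at some $y$, then $\Delta+m\sigma+\sigma^2>0$ for all $\sigma$. Thus $|f(y,t)-f(y,t')|\le2|t-t'|^{1/2}$.

Now follow the solution through $w=(y,t)$ from $y$ to $y'$. The value of $f$ changes by at most $|y'-y|$, and the endpoint is within $(y'-y)^2/2$ of $t+f(w)(y'-y)$. This gives (2.2) with $L=4$. ∎

### 5.1. One bump

Define $\kappa_s^+$ as in (4.5), with $K$ in place of $K_j$. For $t\ne0$, put $m_s(t)=\int\kappa_s^+(y,t)\,dy$. Then
$$m_0(t)=\int\partial_xK(0,y,t)\,dy-\tfrac12\partial_t\int K(0,y,t)\,y\,dy.$$
The first term is even in $t$, and the second is odd.

Suppose that both vanished for every rotation of $K$. The first moment in Definition 1.1 would be locally constant in $t$, hence zero by homogeneity. The second would be independent of $\arg z$, hence zero because it is odd in $z$. So, after a rotation, $m_0(t)=c_\pm|t|^{-3/2}$ for $\pm t>0$, with $(c_+,c_-)\ne(0,0)$.

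Fix $a\in C_c^\infty(-2,2)$ with $0\le a\le1$ and $a=1$ on $[-1,1]$. For $|t|>2$, put $V_s(t)=\int a(t')m_s(t'-t)\,dt'$. Then $V_0$ is nonconstant on $J=(3,4)$ or on $J=(-4,-3)$. Choose $e\in C_c^\infty((0,1)\times J)$ with mean zero, and $c,s_0\in(0,1]$, such that
$$\Big|\int e(y,t)V_s(t)\,dy\,dt\Big|\ge4c\qquad\text{for }|s|\le s_0 .$$
For small $\varepsilon>0$ and integers $0\le i\le1/(4\varepsilon)$, define
$$\psi(y,t)=\varepsilon a(\varepsilon y)a(t),\qquad I=[-2/\varepsilon,2/\varepsilon]\times[-4,4],\qquad e_i(y,t)=e(y-i,t).$$
Note that $|\nabla^\psi\psi|\lesssim\varepsilon^2$ and $\int\nabla^\psi\psi=0$. Write $S_s$ for $S_\ell$ with $\ell=sy$.

**Lemma 5.2.** *There is $\lambda\ge10$ such that the following holds for all small $\varepsilon$. Let $f=sy+u\circ S_s^{-1}$ be intrinsic Lipschitz, where $|s|\le s_0$, $|u|\le\varepsilon$, and $u=\psi$ on $\lambda I$. Then $|\tau(f,e_i\circ S_s^{-1})|\ge3c\varepsilon$ for all $i$.*

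*Proof.* Let $w=(y_0,t_0)\in\operatorname{spt}e_i$. Then $x'=u(w+\xi)$ vanishes for $\|\xi\|<1$. By (4.2) and oddness,
$$\sum_j\int K_j(D_f(S_sw,w'))\,dw'=\int\big[K(sy+x',y,t-x'y/2)-K(sy,y,t)\big]\,d\xi .$$
By (1.1), the right side is $\int u(w+\xi)\kappa_s^+(\xi)\,d\xi+O(\varepsilon^2)$. Since $|\kappa_s^+(\xi)|\lesssim\|\xi\|^{-4}$, this equals
$$\varepsilon V_s(t_0)+O(\varepsilon\lambda^{-1/2}+\varepsilon^2).$$
Integrate against $e_i$, and take $\lambda$ large. ∎

### 5.2. Many layers

Fix a small $\varepsilon$. Starting with $\phi_0=0$, we construct $\phi_n\in C_c^\infty((0,1)^2)$ such that $g_n=\nabla^{\phi_n}\phi_n$ satisfies
$$|g_n|\le s_0,\qquad\int g_n^2\le C_1n\varepsilon^4 .\tag{5.1}$$
We continue while $C_1n\varepsilon^4\le s_0^2/8$, that is, for $N\sim\varepsilon^{-4}$ steps.

Given $\phi_n$, Chebyshev's inequality provides a compact set $G\subset(0,1)^2$ of area at least $1/4$ on which $|g_n|\le s_0/2$. Let $r=2^{-k}$ be very small. For $v\in G$, define $P_v$ by (4.1) using $\phi_n$, and put $s=g_n(v)$ and $\Xi_v=P_v\circ S_s$.

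As $r\to0$, the function $\phi_n$ in the coordinates $P_v$ tends to $sy$ in $C^1_{\rm loc}$, uniformly in $v$. It follows that, when $\Xi_v(\lambda I)$ meets $\Xi_{v'}(\lambda I)$, the map $\Xi_v^{-1}\Xi_{v'}$ is within $o(1)$ of a translation on bounded sets.

Choose a maximal set of points $v\in G$ with disjoint boxes $\Xi_v(\lambda I)$. The boxes $\Xi_v(3\lambda I)$ then cover $G$, so there are $\gtrsim\varepsilon r^{-3}$ chosen points. Put
$$\phi_{n+1}=\phi_n+r\sum_v\psi\circ\Xi_v^{-1}.$$
By (4.3), on $I$ we have
$$g_n\circ\Xi_v=s+o(1),\qquad g_{n+1}\circ\Xi_v=s+\nabla^\psi\psi+o(1).$$
Since $\nabla^\psi\psi$ has mean zero and size $O(\varepsilon^2)$, (5.1) holds for $n+1$ when $r$ is small. By Lemma 5.1, $\phi_{n+1}$ is intrinsic 4-Lipschitz.

In the coordinates $P_v$, the functions $\phi_{n+1}$ are locally equicontinuous. Every subsequential limit as $r\to0$ has the form in Lemma 5.2. So, for small $r$ and all chosen $v$ and all $i$,
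$$|\tau(\phi_{n+1},e_i\circ\Xi_v^{-1})|>2c\varepsilon r^3.\tag{5.2}$$
By continuity of $\tau$, we can also take $r$ so small that the finitely many inequalities (5.2) from earlier steps remain true for $\phi_{n+1}$. Finally, take $r$ less than half its previous value. This completes the construction.

### 5.3. Conclusion

All the test functions $e_i\circ\Xi_v^{-1}$ satisfy (5.2) with $\phi_N$. They also satisfy the hypotheses of Lemma 2.2 on the graph of $\phi_N$, with centres $v_i=\Xi_v(i,0)$ and constants independent of $\varepsilon$. Indeed, the boxes of one step are disjoint, and
$$\Xi_v(i+y,t)=v_i+\big(ry,\ r(\phi_n(v)+sri)y+r^2(t+sy^2/2)\big),\qquad\phi_N(v_i)=\phi_n(v)+sri+O(r).$$

Let $M_\varepsilon$ be the bound for $K$ on the part of this graph over $[-1,2]^2$. For each partial sum of the $K_j$, the contribution of the rest of the graph to $T1$ has oscillation $O(1)$ on $(0,1)^2$. The test functions have mean zero, and each step supplies $\gtrsim r^{-3}$ of them. Thus (2.3) and (5.2) give
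$$(1+M_\varepsilon)^2\gtrsim\sum r^{-3}|\tau(\phi_N,e_i\circ\Xi_v^{-1})|^2\gtrsim N\varepsilon^2\sim\varepsilon^{-2}.$$

Let $\phi^{(m)}$ be the function $\phi_N$ obtained from $\varepsilon_m$, where $\varepsilon_m\to0$. Then $\phi(y,t)=\sum_m\phi^{(m)}(y-3m,t)$ is smooth and satisfies $|\nabla^\phi\phi|\le1$. Its graph is intrinsic Lipschitz by Lemma 5.1. It contains left translates of all the pieces just considered, so $K$ is unbounded on it. ∎
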